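# Algebraic Spaces as Quotients of Quasi-projective Schemes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Most moduli spaces are constructed as quotients $W/G$, where $W$ is a locally closed subscheme of a Hilbert scheme and $G$ is a linear algebraic group. The scheme $W$ is quasi-projective, but the quotient keeps little of this property. If the action is proper, then $W/G$ is a separated algebraic space, and it can be a non-projective toric variety or fail to be a scheme at all. Kollár showed that non-quasi-projective quotients occur among moduli spaces of smooth polarized varieties, and he raised the following problem.

**1.1 Question** [Kollár06, Question 43]. *Which algebraic spaces are geometric quotients of quasi-projective schemes?*

**1.2 Clarification.** Two kinds of geometric quotients are used in moduli theory: quotients by proper actions, and the good quotients of geometric invariant theory in which all orbits are closed. We treat both. We also consider good quotients with no condition on the orbits. The definitions are recalled in (2.1).

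**1.3 Known Cases.** The earlier results show that various classes of spaces are quotients.

A toric variety is a good quotient of a quasi-affine variety, and this quotient is geometric in the simplicial case [Cox95]. A normal variety in which any two points have a common affine neighborhood embeds into a toric variety [Włodarczyk93], so it is also a good quotient of a quasi-affine scheme. Schemes with an ample family of line bundles are quotients of quasi-affine schemes by free torus actions [Hausen02; Brenner-Schröer03].

A space has the *resolution property* if every coherent sheaf is a quotient of a vector bundle. By [Totaro04; Gross17], this holds iff it carries a principal $GL_n$-bundle with quasi-affine total space. The resolution property holds for separated spaces of dimension 2 [Schröer-Vezzosi04; Gross12; Mathur21], and outside codimension 3 on any variety [Mathur-Schröer23]. Possible toric counterexamples are studied in [Payne09]. To our knowledge, it was not known whether every separated algebraic space of finite type is a geometric quotient as in (1.2).

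We prove three theorems. The first is a criterion for normal spaces.

**1.4 Theorem.** *For a normal and irreducible algebraic space $X$ the following are equivalent.*

*(1.4.1) $X$ is the geometric quotient of a quasi-projective scheme by a proper action of an affine group scheme.*

*(1.4.2) $X$ is a good and geometric quotient of a quasi-projective scheme by a reductive group.*

*(1.4.3) $X$ is the geometric quotient of a quasi-affine scheme by a proper action of some $GL_N$.*

*(1.4.4) There is a finite surjective morphism $X'\to X$ such that $X'$ has the resolution property.*

The main result says that these conditions can fail.

**1.5 Theorem.** *Over every algebraically closed field there is a complete normal variety $X$ of dimension 5, no finite cover of which has the resolution property. Thus $X$ is not a geometric quotient of a quasi-projective scheme in either of the senses of (1.2).*

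The obstruction disappears once non-closed orbits are allowed.

**1.6 Theorem.** *Every separated algebraic space $X$ of finite type is a good quotient of a quasi-affine scheme of finite type by some $GL_N$. If $X$ is a scheme, one can use a torus instead.*

**1.7 Comments.**

(1.7.1) The case of the trivial cover in (1.5) gives a negative answer to [Totaro04, Question 1] for separated schemes. That case does not suffice for (1.1), because equivariant bundles do not descend when there are stabilizers. We have to control covers with arbitrary degree, ramification and singularities. We do this with a numerical obstruction that is unchanged by alterations.

(1.7.2) In (1.6) the space $X$ need not be normal or reduced.

(1.7.3) We make no claim about geometric quotients that neither are good nor come from a proper action. We also do not decide whether 5 is the smallest possible dimension in (1.5).

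For moduli problems we obtain the following.

**1.8 Corollary.** *The variety $X$ of (1.5) has no finite morphism to a geometric quotient $W/G$, where $W$ is quasi-projective and the affine group scheme $G$ acts properly. In particular, $X$ is not a subspace of any moduli space $U/PGL_{n+1}$, where $U$ is a locally closed subscheme of a Hilbert scheme of $\mathbb P^n$ on which $PGL_{n+1}$ acts properly.*

**1.9 Contents of the Sections.** Section 2 proves (1.4), using Seshadri's covers and the Frobenius morphism.

Section 3 studies a threefold $V$ with 192 disjoint lines. The lines impose a strong inequality on divisors on every alteration of $V$. Section 4 compares this with Bogomolov's inequality. The outcome is that a bundle which is trivial over the lines, and whose second Chern character has degree zero, is semistable.

In section 5 we map $V$ to a normal fivefold in such a way that both conditions become automatic. This gives (1.5) and (1.8).

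Section 6 proves (1.6) and is independent of sections 3–5.

**1.10 Technical Assumptions.** The base field $k$ is algebraically closed, of any characteristic. Schemes, algebraic spaces and group schemes are separated and of finite type over $k$. Varieties are integral schemes. Reductive groups are smooth, but not necessarily connected. A *finite cover* is a finite surjective morphism.

## 2. Quotients and Finite Covers

In this section we translate (1.1) into a question about vector bundles.

**2.1 Definition.** An action of $G$ on $W$ is *proper* if $G\times W\to W\times W$ is proper. Let $f:W\to X$ be a $G$-invariant morphism.

(2.1.1) $f$ is a *topological quotient* if it is universally submersive and each geometric fiber is one orbit, as a set.

(2.1.2) $f$ is a *geometric quotient* if, in addition, $\mathcal O_X=(f_*\mathcal O_W)^G$.

(2.1.3) If $G$ is reductive, $f$ is a *good quotient* if it is affine and $\mathcal O_X=(f_*\mathcal O_W)^G$.

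We need the following general results.

**2.2 Theorem.** *Let an affine group scheme $G$ act properly on $W$.*

*(2.2.1)* [Kollár97, 2.5, 2.9] *$G$ acts properly on every space with a $G$-morphism to $W$. A topological quotient by a proper action is automatically separated.*

*(2.2.2)* [Kollár97, 3.11–13] *Let $f:W\to X$ be a topological quotient. Then $f$ is affine, and its base changes are topological quotients. The morphism $W\to \operatorname{Spec}_X(f_*\mathcal O_W)^G$ is a geometric quotient, and its target maps to $X$ by a finite universal homeomorphism.*

*(2.2.3)* [Seshadri72, Theorem 6.1; Kollár97, 4.2] *If $G$ is smooth, there are a principal $G$-bundle $P\to X'$ and a finite surjective $G$-morphism $P\to W$.*

*(2.2.4)* [Kollár97, 6.6] *In characteristic $p$, let $X_1\to X$ be any finite universal homeomorphism. For some $q=p^r$ the geometric Frobenius morphism factors as $X_1\to X\to X_1^{(q)}$.*

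**2.3 Remarks.**

(2.3.1) If $h:X''\to X'$ is finite and $X'$ has the resolution property, then so does $X''$. Indeed, $h^*h_*F\to F$ is surjective for every coherent $F$.

(2.3.2) Let $G\subset GL_N$ be reductive. Then $GL_N/G$ is affine [Richardson77]. If $W$ is an affine (resp. quasi-affine) $G$-scheme, then $GL_N\times^GW$ is affine (resp. quasi-affine) over $GL_N/G$, hence is itself affine (resp. quasi-affine). Replacing $(G,W)$ by $(GL_N,GL_N\times^GW)$ preserves properness of the action, geometric quotients and good quotients.

**2.4 Proposition.** *Let an affine group scheme $G$ act properly on a quasi-projective scheme $W$, and let $W\to X$ be a topological quotient with $X$ irreducible. Then some finite cover of $X$ has the resolution property.*

*Proof.* Let $G_0$ be the reduced identity component of $G$. Apply (2.2.3) to $G_0$, and replace $X'$ by the normalization of a component that dominates $X$. We get a principal $G_0$-bundle $P\to X'$ and a finite $G_0$-morphism $P\to W$. Here $P$ is a normal quasi-projective variety, and $X'$ is separated by (2.2.1).

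The fibers of $P\to X$ have dimension at most $\dim G$, so $X'\to X$ is quasi-finite. A closed subset of $X'$ gives a closed $G_0$-invariant subset of $W$. The union of its finitely many $G(k)$-translates is closed, and is the full preimage of its image in $X$. This image is therefore closed. The same argument applies after any base change. Thus $X'\to X$ is a finite cover.

Since $P$ is normal and $G_0$ is connected, $P$ has an ample $G_0$-linearized line bundle $L$ [Sumihiro74]. Let $F$ be a coherent $G_0$-sheaf on $P$. For $m\gg0$, the sheaf $F\otimes L^m$ is generated by a finite dimensional $G_0$-module $A$ of sections. This gives an equivariant surjection $A\otimes L^{-m}\to F$, which descends to $X'$. ∎

**2.5 Proposition.** *Let $f:W\to X$ be a good and geometric quotient of a quasi-projective scheme by a reductive group $G$, with $X$ irreducible. Then some finite cover of $X$ has the resolution property.*

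*Proof.* Choose a torus $T\subset G$ of maximal dimension such that the fixed locus $W^T$ dominates $X$. Let $C$ be the identity component of the centralizer of $T$. Let $W_1$ be an irreducible component of $W^T$ that dominates $X$, with reduced structure, and set
$$X_1=\operatorname{Spec}_X(f_*\mathcal O_{W_1})^C.$$
For an affine $G$-variety $Y$, the morphism $Y^T/\!\!/N_G(T)\to Y/\!\!/G$ is finite [Luna75; BGM19]. Also, $C$ has finite index in $N_G(T)$, and equivariant closed immersions induce finite morphisms of reductive quotients. Hence $X_1\to X$ is a finite cover.

For a smooth subgroup $H\supset T$ of $G$ we have $(\mathfrak g/\mathfrak h)^T=\mathfrak g^T/\mathfrak h^T$. Thus the $C$-orbits in the $T$-fixed locus of a $G$-orbit are open, hence also closed. So all $C$-orbits on $W_1$ are closed, and $W_1\to X_1$ is a geometric quotient. Fiber dimension is upper semicontinuous and orbit dimension is lower semicontinuous, so these orbits all have the same dimension.

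Let $w$ be the geometric generic point of $W_1$. Its $G$-orbit is affine, so its reduced stabilizer $G_w$ is reductive [Richardson77]. Every torus in $G_w$ is conjugate in $G$ to a torus defined over $k$, and the fixed locus of the latter dominates $X$. Hence $T$ is a maximal torus of $G_w$, and it has finite index in its centralizer in $G_w$.

Therefore $C/T$ acts on $W_1$ with finite stabilizers. Over an affine étale chart of $X_1$ all points are properly stable, so the action is proper there [Mumford-Fogarty82, Corollary 2.5]. Since $X_1$ is separated, the action on $W_1$ is proper. Now apply (2.4) to $X_1$. ∎

**2.6 Proof of (1.4).** Condition (1.4.3) implies (1.4.1), and it implies (1.4.2) by (2.2.2). Each of these implies (1.4.4), by (2.4) and (2.5).

Assume (1.4.4). By (2.3.1) we may assume that $X'$ is the normalization of $X$ in a finite normal field extension, with automorphism group $\Gamma$. By [Totaro04, Theorem 1.1] there is a principal $GL_n$-bundle $P\to X'$ with $P$ quasi-affine.

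Let $P'$ be the fiber product over $X'$ of the bundles $\gamma^*P$ for $\gamma\in\Gamma$. It is affine over $P$, hence quasi-affine. The reductive group $G=(GL_n)^\Gamma\rtimes\Gamma$ acts on $P'$, and $[P'/G]=[X'/\Gamma]$. So the action is proper and generically free, with geometric quotient $X_1=X'/\Gamma$. In characteristic zero $X_1=X$, and (2.3.2) finishes the proof.

In characteristic $p$, the morphism $X_1\to X$ is a finite universal homeomorphism. Take $X\to X_1^{(q)}$ as in (2.2.4) and set
$$W=\operatorname{red}\bigl(P'^{(q)}\times_{X_1^{(q)}}X\bigr).$$
This scheme is finite over $P'^{(q)}$, hence quasi-affine. By (2.2.1–2), $G^{(q)}$ acts properly on it, and $W/G^{(q)}\to X$ is a finite universal homeomorphism with reduced source. Over a dense open subset, $W\to X$ is a principal bundle. So $W/G^{(q)}\to X$ is birational, and it is an isomorphism because $X$ is normal. Again we conclude by (2.3.2). ∎

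## 3. A Threefold with Many Lines

Here we prove the numerical inequality on which (1.5) rests.

**3.1 Notation.** Set $Q=(\mathbb P^1)^4$. Let $L_i$ be the pull-back of $\mathcal O(1)$ from the $i$th factor, and let $H=\sum L_i$. A *line of type $i$* is a fiber of the projection $Q\to(\mathbb P^1)^3$ that forgets the $i$th factor. Let $V\in|2H|$ be a general member. It is a smooth threefold. We also write $H$ for its pull-back to any variety over $Q$.

**3.2 Lemma.**

*(3.2.1) $V$ contains exactly 48 lines of each type. These 192 lines are pairwise disjoint, and each has normal bundle $\mathcal O(-1)\oplus\mathcal O(-1)$.*

*(3.2.2) Every $\mathbb Q$-divisor $D$ on $V$ is numerically equivalent to some $\sum a_iL_i$. Its degree on a line of type $i$ is $a_i$, and*
$$D\cdot H^2=12\sum a_i,\qquad D^2\cdot H=4\Bigl(\sum a_i\Bigr)^2-4\sum a_i^2 .$$

*Proof.* With coordinates $(x:y)$ on the $i$th factor, the equation of $V$ is $x^2f_0+xyf_1+y^2f_2$. Here the $f_j$ are general forms of degree $(2,2,2)$ on $(\mathbb P^1)^3$. The lines of type $i$ in $V$ correspond to the common zeros of the $f_j$. By Bertini's theorem these are $2^3\cdot 3!=48$ reduced points. The normal bundle of such a line is the kernel of $(x^2,xy,y^2):\mathcal O^3\to\mathcal O(2)$, which is $\mathcal O(-1)^2$.

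Pairs of distinct intersecting lines in $Q$ form a 4-dimensional family, and containing such a pair imposes 5 conditions on $|2H|$. So $V$ contains no such pair.

The first claim of (3.2.2) follows from the weak Lefschetz theorem. The formulas hold because, on $V$, we have $L_i^2=0$ and $L_iL_jL_l=2$ for distinct $i,j,l$. ∎

**3.3 Definition.** Let $g:Y\to V$ be a morphism. An irreducible curve $C\subset Y$ is *special* if $g(C)$ is contained in one of the 192 lines. We allow $g(C)$ to be a point.

Let $\sigma:V'\to V$ be the blow-up of all 192 lines. The exceptional divisor over a line $e$ is $F_e\cong\mathbb P^1\times\mathbb P^1$, with normal bundle $\mathcal O(-1,-1)$.

**3.4 Remark.** We use the Hodge index theorem in the following form. Let $Y$ be a smooth projective threefold and $H$ a nef divisor with $H^3>0$. Then the quadratic form $N\mapsto N^2\cdot H$ is negative semidefinite on the space of $\mathbb Q$-divisors with $N\cdot H^2=0$.

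**3.5 Proposition.** *Let $Y$ be a smooth projective threefold and $g':Y\to V'$ a surjective morphism. Let $\Lambda$ be a $\mathbb Q$-divisor on $Y$ such that*

*(3.5.1) $\Lambda\cdot C\le0$ for every special curve $C$, and*

*(3.5.2) $\Lambda\cdot H^2>0$.*

*Then $\Lambda^2\cdot H<0$.*

*Proof.* Let $\delta=\deg g'$ and write
$$D':=\tfrac1\delta\, g'_*\Lambda\equiv\sigma^*D+\sum_e m_eF_e,\qquad D=\sum a_iL_i .$$
By (3.5.2) we have $\sum a_i>0$.

Let $c\subset F_e$ be a member of the ruling that $\sigma$ does not contract. Write $g'^*F_e=\sum n_jG_j$ with $n_j>0$. The class $g'^*[c]$ is the sum, with multiplicities $n_j$, of the pull-backs of the free pencil $|c|$ by the morphisms $G_j\to F_e$. So it is represented by an effective combination of special curves. By the projection formula and (3.5.1),
$$D\cdot e-m_e=D'\cdot c=\tfrac1\delta\,\Lambda\cdot g'^*[c]\le0 .$$
Thus $m_e\ge a_i$ for every line $e$ of type $i$.

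Set $b=\sum_i\max\{a_i,0\}^2$, so $b>0$. Then
$$\sum_e m_e^2\ge48b,\qquad \Bigl(\sum a_i\Bigr)^2\le4b,\qquad \sum a_i^2\ge b .$$
Since $F_e^2\cdot H=-1$ and $\sigma^*D\cdot F_e\cdot H=0$, (3.2.2) gives
$$D'^2\cdot H=D^2\cdot H-\sum_e m_e^2\le12b-48b<0 .$$

Finally, set $N=\Lambda-g'^*D'$. Then $g'_*N=0$, so $N\cdot H^2=0$ and $N\cdot g'^*D'\cdot H=0$. By (3.4),
$$\Lambda^2\cdot H=\delta\,(D'^2\cdot H)+N^2\cdot H<0. \qquad ∎$$

## 4. Vector Bundles Trivial over the Lines

We now show that an unstable bundle would produce a divisor that violates (3.5).

**4.1 Notation.** Let $Y$ be a smooth projective threefold and $H$ a nef divisor with $H^3>0$. The slope of a torsion free sheaf $E$ is $\mu(E)=c_1(E)\cdot H^2/\operatorname{rank}E$. We call $E$ *strongly semistable* if it and all of its Frobenius pull-backs are slope semistable. In characteristic zero, Frobenius pull-backs are to be omitted throughout.

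**4.2 Theorem** [Langer04, 2.7, 3.2] (see also [GSSW21]). *In the situation of (4.1):*

*(4.2.1) Some iterated Frobenius pull-back of $E$ has a Harder–Narasimhan filtration with strongly semistable quotients.*

*(4.2.2) If $E$ is strongly semistable of rank $r$, then $c_1(E)^2\cdot H\ge 2r\operatorname{ch}_2(E)\cdot H$.*

The passage from (4.2.2) to a divisor of nonnegative square in the next proof is a weighted version of the classical argument of [Bogomolov78].

**4.3 Theorem.** *Let $Y$ be a smooth projective threefold, $g:Y\to V$ a surjective morphism, and $E$ a nonzero vector bundle on $Y$. Assume that*

*(4.3.1) $E$ is trivial on every special curve, and*

*(4.3.2) $\operatorname{ch}_2(E)\cdot H=0$.*

*Then $E$ is semistable of slope 0.*

*Proof.* We may replace $E$ by a Frobenius pull-back. We may also pull back by a birational morphism from another smooth projective threefold. Both operations preserve the assumptions. The second also preserves slopes and strong semistability, because exceptional divisors have intersection number zero with $H^2$.

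We use (4.2.1), and then resolution of singularities for threefolds ([Cossart-Piltant09] in positive characteristic). Thus we may assume that $g$ factors through $V'$ and that there is a filtration by subbundles
$$0=E_0\subset E_1\subset\dots\subset E_s=E$$
with strongly semistable quotients. Let $E_j/E_{j-1}$ have rank $r_j$, first Chern class $D_j$ and slope $\mu_j$, where $\mu_1>\dots>\mu_s$. Set
$$\Lambda=\sum_j\mu_jD_j,\qquad v=\Lambda\cdot H^2=\sum_j r_j\mu_j^2 .$$
We have to prove that $v=0$. Assume that $v>0$.

Summation by parts gives
$$\Lambda=\sum_{j<s}(\mu_j-\mu_{j+1})\,c_1(E_j)+\mu_s\,c_1(E).$$
On a special curve, $E$ has degree 0 and each $E_j$ has degree at most 0, by (4.3.1). So $\Lambda$ satisfies (3.5.1–2), and therefore
$$\Lambda^2\cdot H<0. \tag{4.3.3}$$

On the other hand, let $h=H^3$, computed on $Y$, and write
$$D_j=\frac{r_j\mu_j}{h}H+N_j,\qquad\text{where } N_j\cdot H^2=0 .$$
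By (3.4), $\|N\|^2=-N^2\cdot H$ defines a seminorm on such classes. Summing (4.2.2) over the graded pieces and using (4.3.2), we get
$$0\le\sum_j\frac{D_j^2\cdot H}{r_j}=\frac vh-\sum_j\frac{\|N_j\|^2}{r_j}.$$
The Cauchy–Schwarz inequality now gives
$$\Bigl\|\sum_j\mu_jN_j\Bigr\|^2\le\Bigl(\sum_jr_j\mu_j^2\Bigr)\Bigl(\sum_j\frac{\|N_j\|^2}{r_j}\Bigr)\le\frac{v^2}h .$$
Since $\Lambda=(v/h)H+\sum\mu_jN_j$, it follows that
$$\Lambda^2\cdot H=\frac{v^2}h-\Bigl\|\sum_j\mu_jN_j\Bigr\|^2\ge0 .$$
This contradicts (4.3.3). ∎

## 5. A Complete Variety Which Is Not a Quotient

We construct a morphism $V\to X$ that contracts the lines and sends the surface class $H\cdot V$ to zero in homology. As in Hironaka's examples, $X$ is glued from pieces of different projective birational models.

**5.1 Notation.** Set $M=Q\times\mathbb P^2$. Let $p_i:M\to(\mathbb P^1)^3\times\mathbb P^2$ be the projection that forgets the $i$th factor of $Q$. Choose seven distinct points $b_0$ and $b_{ij}$ $(1\le i<j\le4)$ in $\mathbb P^2$. We identify $V$ with $V\times\{b_0\}$.

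Let $S_{ij}\subset Q\times\{b_{ij}\}$ be a copy of $\mathbb P^1\times\mathbb P^1$ on which the $i$th and $j$th coordinates vary and the other two are constant. Let $K\subset M$ be the disjoint union of $V$ and the six surfaces $S_{ij}$.

On $Q$ we have $H\cdot V=2H^2=4\sum_{i<j}L_iL_j$. So on $M$ there is a rational equivalence of 2-cycles
$$H\cdot V\sim4\sum_{i<j}S_{ij}. \tag{5.1.1}$$

**5.2 Lemma.** *There is a normal, irreducible and ample divisor $Z\subset M$ containing $K$, such that every fiber of any $p_i$ that lies in $Z$ already lies in $K$.*

*Proof.* Let $A=\mathcal O_M(1,1,1,1,1)$. Choose $d_0$ such that $I_K\otimes A^{d_0}$ is globally generated, and let $Z$ be a general member of $|I_K\otimes A^{d_0+5}|$.

This linear system embeds $M\setminus K$, so $Z\setminus K$ is smooth. Since $Z$ is a hypersurface of dimension 5 and $\dim K=3$, it is normal. It is connected because it is ample.

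Let $\ell$ be a fiber of $p_i$ that does not lie in $K$. Some section of $I_K\otimes A^{d_0}$ is nonzero on $\ell$. Multiplying it by the sections of $A^5$, we see that containing $\ell$ imposes at least 6 conditions on $Z$. The fibers form a 5-dimensional family, so a general $Z$ contains no such $\ell$. ∎

**5.3 Construction of $X$.** Let $c_i:Z\to Z_i$ be the Stein factorization of $p_i|_Z$. It is a birational morphism to a normal projective variety. By (5.2), its nontrivial fibers are the 48 lines of type $i$ in $V$, together with one ruling on each of the three surfaces $S_{jl}$ with $i\in\{j,l\}$.

Let $\Sigma_i$ be the union of the lines of type $i$ in $V$ and of the surfaces $S_{ij}$ with $j>i$. The closed sets $\Sigma_1,\dots,\Sigma_4$ are pairwise disjoint. Set
$$O_i=Z\setminus\bigcup_{j\ne i}\Sigma_j,\qquad O=Z\setminus\bigcup_j\Sigma_j .$$
Each nontrivial fiber of $c_i$ either lies in $\Sigma_i$ or is disjoint from $O_i$. Hence $X_i=c_i(O_i)$ is open in $Z_i$. The morphism $O_i\to X_i$ is proper, and it identifies $O$ with $X_i\setminus c_i(\Sigma_i)$.

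Glue $X_1,\dots,X_4$ along $O$ to get a normal integral scheme $X$. The $c_i$ glue to a proper and surjective birational morphism $\pi:Z\to X$. The diagonal of $X$ is the image of the diagonal of $Z$ under the proper map $\pi\times\pi$, so it is closed. Thus $X$ is a complete normal variety of dimension 5.

Let $\phi:V\to X$ be the restriction of $\pi$. It contracts the 192 lines and is injective on their complement. Each $\pi(S_{ij})$ is a curve.

We use étale cohomology with coefficients in $\mathbb Q_l$, where $l\neq\operatorname{char}k$, and suppress Tate twists.

**5.4 Lemma.** *For every $\alpha\in H^4(X,\mathbb Q_l)$ we have $\phi^*\alpha\cdot H=0$.*

*Proof.* The variety $M\setminus Z$ is smooth and affine of dimension 6. Hence its compactly supported cohomology vanishes in degrees less than 6, and $H^4(M,\mathbb Q_l)\to H^4(Z,\mathbb Q_l)$ is an isomorphism. Write $\pi^*\alpha=\beta|_Z$. By (5.1.1),
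$$\phi^*\alpha\cdot H=4\sum_{i<j}\beta\cdot S_{ij}=4\sum_{i<j}\pi^*\alpha\cdot S_{ij}.$$
Each term vanishes because $\pi(S_{ij})$ is a curve. ∎

**5.5 Proof of (1.5).** Assume that $\nu:X'\to X$ is a finite cover and that $X'$ has the resolution property. By (2.3.1) we may assume that $X'$ is the normalization of $X$ in a finite normal field extension, with automorphism group $\Gamma$. Since $X$ is normal, $\Gamma$ acts transitively on the geometric fibers of $\nu$. Hence
$$H^4(X,\mathbb Q_l)=H^4(X',\mathbb Q_l)^\Gamma .$$

Choose a smooth surface $B\in|H|$ on $V$, and let $I\subset\mathcal O_X$ be the ideal of $\phi(B)$. There are a vector bundle $E'$ on $X'$ and a surjection $E'\to I\cdot\mathcal O_{X'}$. After replacing $E'$ by $\bigoplus_{\gamma\in\Gamma}\gamma^*E'$, we may assume that $\operatorname{ch}_2(E')=\nu^*\alpha$ for some $\alpha\in H^4(X,\mathbb Q_l)$.

Let $Y$ be a projective resolution of a component of $V\times_XX'$ that dominates $V$. Let $g:Y\to V$ and $\psi:Y\to X'$ be the projections, and set $E=\psi^*E'$.

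A special curve of $Y$ maps to a point of $X$, hence to a point of $X'$. So (4.3.1) holds. By (5.4),
$$\operatorname{ch}_2(E)\cdot H=\deg g\cdot(\phi^*\alpha\cdot H)=0,$$
so (4.3.2) holds. Thus $E$ is semistable of slope 0.

On the other hand, $E$ surjects onto the ideal $I\cdot\mathcal O_Y\subset\mathcal O_Y(-g^*B)$. This ideal is nonzero, since $\phi(V)$ has dimension 3 and $\phi(B)$ has dimension 2. Its slope is at most $-H^3<0$, a contradiction.

The last assertion of (1.5) follows from (1.4). ∎

**5.6 Proof of (1.8).** If $X\to W/G$ is finite, then $W\times_{W/G}X$ is quasi-projective. By (2.2.1–2), $G$ acts properly on it with topological quotient $X$. This contradicts (2.4) and (1.5). ∎

## 6. Good Quotients

We prove (1.6) in two steps. A symmetric group takes us from algebraic spaces to schemes, and a torus takes us from schemes to quasi-affine schemes. For normal spaces the first step is a well known result of Artin [LMB00, 16.6.2]. The second is modeled on the constructions of [Cox95; Hausen02], with coherent sheaves in place of divisors.

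Stalks are taken in the étale topology. Sheaves on a space finite over $X$ are identified with their direct images on $X$.

**6.1 Lemma.** *Let $F_1\supset F_2\supset\cdots$ be coherent sheaves on $X$ such that $\bigcap_n(F_n)_x=0$ for every geometric point $x$. Then $F_n=0$ for $n\gg0$.*

*Proof.* At each of the finitely many associated points $x$ of $F_1$, the modules $H^0_{\mathfrak m_x}((F_n)_x)$ have finite length and zero intersection. So they all vanish for $n\gg0$, and then $F_n$ has no associated points. ∎

**6.2 Lemma.** *For every algebraic space $X$ there is a finite morphism $Y\to X$, with an action of a symmetric group $S_d$ on $Y$ over $X$, such that*

*(6.2.1) $Y$ is a scheme, covered by affine open sets $Y_1,\dots,Y_d$ with $\tau(Y_i)=Y_{\tau(i)}$ for $\tau\in S_d$, and*

*(6.2.2) $(\mathcal O_Y)^{S_d}=\mathcal O_X$.*

*Proof.* Choose an étale surjection $U\to X$ with $U$ affine. Let $d$ be the largest number of points in a geometric fiber. By Zariski's main theorem, $U$ is open in a space $\bar U$ that is finite over $X$. Let $J$ be the ideal of $\bar U\setminus U$, and set
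$$U_n=\operatorname{Spec}_X(\mathcal O_X\oplus J^n),$$
where the algebra is obtained by adjoining a unit to $J^n$. Then $U_n$ is finite over $X$. The ideal $J^n$ cuts out a section $\infty$, whose complement is $U$. The natural morphisms $U_1\to U_n$ are bijective on geometric points.

Let $U_n^d$ be the $d$-fold fiber product over $X$. Call a geometric point of $U_n^d$ over $x$ an *enumeration* if every point of $U_x$ occurs exactly once among its entries. The remaining entries are then $\infty$. The group $S_d$ acts transitively on the enumerations over $x$.

Let $U_x=\{u_1,\dots,u_r\}$. Over an étale neighborhood of $x$, the space $U_1$ is the disjoint union of $r$ sections, which lie in $U$ and pass through the $u_a$, and of a further part whose only point over $x$ is $\infty$. A point of $U_1^d$ over $x$ that is not an enumeration lies in an open and closed subset on which one of these sections is omitted or repeated. Hence the enumerations form a closed subset of $U_1^d$. Let $\mathcal N$ be its ideal.

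Set $R=\mathcal O_{X,x}$ and $y=(u_1,\dots,u_r,\infty,\dots,\infty)$. A section of $U_1^d$ over $\operatorname{Spec}R$ passes through $y$, so $R$ injects into the local ring at $y$. By Krull's intersection theorem and (6.1), the kernel of $\mathcal O_X\to\mathcal O_{U_1^d}/\mathcal N^m$ is zero for $m\gg0$.

Fix such an $m$. Let $Y(1)$ be the subspace defined by $\mathcal N^m$, and let $Y(n)$ be its scheme theoretic image in $U_n^d$. Thus $\mathcal O_{Y(n)}\subset\mathcal O_{Y(1)}$ is the $\mathcal O_X$-subalgebra generated by the images of the $d$ copies of $J^n$. The algebras $\mathcal A_n=(\mathcal O_{Y(n)})^{S_d}$ form a decreasing sequence, and they all contain $\mathcal O_X$.

Let $B$ be the local ring of $Y(1)$ at $y$. It is finite over $R$. By transitivity, $(\mathcal A_1)_x$ injects into $B$. The first $r$ copies of $J^n$ map into $R\subset B$, and the others map into $\mathfrak m_B^n$. So
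$$(\mathcal A_n)_x\subset R+\mathfrak m_B^n .$$
Krull's theorem, applied to the finite $R$-module $B/R$, gives $\bigcap_n(\mathcal A_n/\mathcal O_X)_x=0$. By (6.1), $\mathcal A_n=\mathcal O_X$ for $n\gg0$.

Take $Y=Y(n)$ for such an $n$, and let $Y_i$ be the locus where the $i$th entry lies in $U$. Each $Y_i$ is finite over $U$, hence affine. The $Y_i$ cover $Y$ because $U\to X$ is surjective. ∎

**6.3 Lemma.** *Let $Y$ be a scheme and $j:Y'\hookrightarrow Y$ an affine open subscheme. There are a finitely generated, quasi-coherent, $\mathbb Z$-graded $\mathcal O_Y$-algebra $\mathcal R$ and a global section $t$ of degree 1 such that*

*(6.3.1) $\mathcal R_0=\mathcal O_Y$,*

*(6.3.2) $t$ is invertible over $Y'$, and*

*(6.3.3) $\mathcal R[t^{-1}]=(j_*\mathcal O_{Y'})[t,t^{-1}]$.*

*If a finite group acts on $Y$ and preserves $Y'$, the construction can be made equivariant.*

*Proof.* Set $\mathcal B=j_*\mathcal O_{Y'}$. The kernel of $\mathcal O_Y\to\mathcal B$ is supported on $Y\setminus Y'$. By the Artin–Rees lemma, some power $I_0$ of the ideal of $Y\setminus Y'$ has zero intersection with this kernel. Thus $I_0$ embeds into $\mathcal B$, and $\mathcal O_Y$ embeds into $\mathcal B\times\mathcal O_Y/I_0$.

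Let $\mathcal M\subset\mathcal B$ be the $\mathcal O_Y$-submodule generated by 1 and by finitely many generators of the $k$-algebra $H^0(Y',\mathcal O_{Y'})$. It generates $\mathcal B$ as an $\mathcal O_Y$-algebra. The coherent sheaf $\mathcal M/I_0$ is supported on $Y\setminus Y'$. So some positive power $I$ of $I_0$ satisfies $I\mathcal M\subset I_0$.

Give $\mathcal O_Y/I_0$ degree 0, and let
$$\mathcal R\subset\mathcal B[t,t^{-1}]\times\mathcal O_Y/I_0$$
be the $\mathcal O_Y$-subalgebra generated by $(\mathcal Mt,0)$ and $(It^{-1},0)$. We write $t$ for $(t,0)$.

A nonempty product of generators of total degree 0 lies in $(I_0,0)$, which is contained in $\mathcal O_Y$. This gives (6.3.1). Over $Y'$ the second factor vanishes and $I$ is the unit ideal, which gives (6.3.2). Inverting $t$ kills the second factor and leaves the algebra generated by $\mathcal M$ and $t^{\pm1}$. This is (6.3.3).

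In the equivariant case, choose the set of generators of $H^0(Y',\mathcal O_{Y'})$ to be stable under the group. ∎

**6.4 Proof of (1.6).** Take $Y=\bigcup Y_i$ as in (6.2). Apply (6.3) to $Y_1$, equivariantly for the stabilizer of 1 in $S_d$. Transport the result by $S_d$ to get algebras $\mathcal R^{(i)}$ with sections $t_i$. Set
$$W=\operatorname{Spec}_Y\bigl(\mathcal R^{(1)}\otimes_{\mathcal O_Y}\dots\otimes_{\mathcal O_Y}\mathcal R^{(d)}\bigr).$$
This is a scheme of finite type, affine over $X$, with an action of $G=\mathbb G_m^d\rtimes S_d\subset GL_d$.

By (6.3.1) the invariants of $\mathbb G_m^d$ are $\mathcal O_Y$, and then by (6.2.2) the invariants of $G$ are $\mathcal O_X$. So $W\to X$ is a good quotient.

The $t_i$ are global functions on $W$. By (6.3.2) the open sets $(t_i\ne0)$ cover $W$. By (6.3.3) the set $(t_i\neq0)$ is affine over $Y_i$, hence affine. Therefore $W$ is quasi-affine. By (2.3.2) we can replace $G$ by $GL_d$.

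If $X$ is a scheme, take $Y=X$ with any finite affine cover, and use $G=\mathbb G_m^d$. ∎
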